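\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aa}{\mathbb A}
\newcommand{\EE}{\mathbb E}
\newcommand{\Cc}{\mathfrak C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Xcr}{\mathcal X_{cr}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial_\infty}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\SL}{\operatorname{SL}}

\title{Spaces of semisimple actions in nonpositive curvature}
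\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every isometric action of a finitely generated group on a
finite-dimensional CAT(0) space has a unique semisimplification. It is
classified by a character, made of the edge lengths of harmonic
equivariant graphs. For symmetric spaces and arbitrary Euclidean
buildings, semisimplification commutes with ultralimits, and the
semisimple actions form the largest Hausdorff quotient of the space of
all actions. This gives a compactification of higher rank character
varieties in which each boundary point is one well-defined minimal
action. We show that the marked length spectrum does not determine
this action.
\end{abstract}

\maketitle

\section*{Introduction}

Consider a group $\Ga$ with a finite generating set $S$, acting by
isometries on a complete CAT(0) space $X$. We are interested in the
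semisimple part of this action, and in how it varies with the action
and with the space.

Suppose first that $X$ is the symmetric space or the building of a
reductive group $G$ over a local field, and that $\Ga$ acts through $G$.
A fixed point at infinity allows one to project the representation to a
Levi subgroup. Parreau \cite{ParCR} proved that repeating this operation
leads to a completely reducible representation, unique up to conjugacy.
She also proved that the classes of such representations form the
largest Hausdorff quotient $\Xcr$ of $\Hom(\Ga,G)/G$. Her paper is set
in general CAT(0) spaces, but these two results use the algebraic
structure of $G$. She observes that separation fails in the Euclidean
plane, where rotations can converge to a translation.

The problem comes back at the boundary of $\Xcr$. In rank one,
representations degenerate to actions on real trees \cite{Bes,PauInv}.
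An irreducible minimal action on a tree is determined by its translation
lengths \cite{CuMo}, and the length topology agrees with the equivariant
Gromov--Hausdorff topology \cite{PauTrees}. The boundary can therefore be
treated as a space of actions. In higher rank, representations degenerate
to actions on Euclidean buildings \cite{PauDg}, and Parreau compactified
$\Xcr$ by marked length spectra \cite{ParComp}. However, no canonical
action is attached to a boundary point. Le \cite{Le} points out that the
correspondence is one-to-many, and that it is unclear what the different
actions have in common.

We treat the two problems together. An action is called \emph{semisimple}
if it has no proper invariant closed convex subset and if each fixed point
at infinity is opposite to a fixed point. A fixed point $\xi$ at infinity
gives a new action, the \emph{reduction} at $\xi$, on the product of a
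line with the space transverse to $\xi$. The \emph{character} of an action
records, for each finite weighted graph with edges labelled in $\Ga$, the
edge lengths of an equivariant realization of least energy. A single loop
gives a translation length. Our first result is a Jordan--H\"older and
Brauer--Nesbitt theorem.

\begin{thA}
Let $\Ga$ act on a complete CAT(0) space $X$ of telescopic dimension at
most $n$.
\begin{enumerate}
\item After at most $n$ reductions and restriction to an invariant
closed convex subset, one obtains a semisimple action. Up to equivariant
isometry, it does not depend on any choice. We call it the
\emph{core} of $X$.
\item Two such actions have equivariantly isometric cores if and only if
they have the same character.
\end{enumerate}
\end{thA}

The hypothesis holds for all finite-dimensional spaces, all Gromov
hyperbolic ones and all proper cocompact ones. No local compactness is
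needed.

We then turn to separation. Fix a Weyl group. A \emph{model space} is a
complete Euclidean building of that type, or a fixed symmetric space of
that type with its metric multiplied by a factor $\kappa\le 1$. The
buildings need not be discrete, locally compact or algebraic. Lengths in
model spaces take values in a Weyl chamber, and Theorem A holds for these
refined lengths as well.

\begin{thB}
\begin{enumerate}
\item For actions on model spaces, the character commutes with ultralimits.
\item The cores of these actions form a locally compact metrizable space
$\Sc$, on which convergence of characters is equivariant Gromov--Hausdorff
convergence. It is the largest Hausdorff quotient of the space of pointed
actions by changes of base point.
\item Let $X$ be a proper geodesically complete CAT(0) space on which
$\Isom(X)$ acts cocompactly, without fixed point at infinity. The character
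is continuous on $\Hom(\Ga,\Isom(X))$ for every $\Ga$ if and only if $X$
has no factor $\RR^2$.
\end{enumerate}
\end{thB}

So, for the spaces in (3), the Euclidean plane is the only obstruction to
continuity. We do not know whether this remains true without geodesic
completeness.

\begin{thC}
Let $G$ be a connected adjoint real semisimple group without compact
factor, or a semisimple group over a non-archimedean local field.
\begin{enumerate}
\item The space $\Xcr(\Ga,G)$ has an
$\operatorname{Out}(\Ga)$-equivariant compactification whose boundary
points are homothety classes of semisimple actions on convex subsets of
Euclidean buildings. It maps onto Parreau's compactification.
\item For $G=\SL_3(\RR)$ and $\Ga$ a nonabelian free group or a closed
orientable surface group of genus at least $2$, this map has an
uncountable fibre.
\end{enumerate}
\end{thC}

Thus the rank one theory of \cite{CuMo,PauTrees} fails in higher rank when
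stated for loops, and holds once loops are replaced by graphs.

Several tools come from earlier work. Transverse spaces are due to Leeb
\cite{Leeb}, and their iteration appears in \cite{Cap}. That two minimal
subsets of one space are parallel is classical, see \cite{Mon}. Limits of
metrics on iterated convex hulls were used by Korevaar and Schoen
\cite{KoSc}, and minimal networks in buildings by Le \cite{Le}. We rely on
Caprace--Lytchak \cite{CaLy} for finite-dimensional spaces, on
Caprace--Monod \cite{CaMo} for Theorem B(3), and on \cite{ParCR} for a
symmetric space at fixed scale. The real spectrum compactification
\cite{BIPP} also attaches actions to boundary points; its points retain
algebraic data that the geometry of the action does not see. A space of
all actions on real hyperbolic spaces is studied in \cite{DuSi}.

\section{Notation and background}

\subsection{CAT(0) spaces}\label{s:cat}
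All CAT(0) spaces are complete and nonempty. We refer to \cite{BrHa} for
their basic properties. Given an action of $\Ga$ on $X$, put
\[
d_S(x)=\Big(\sum_{s\in S}d(x,sx)^2\Big)^{1/2},\qquad \lambda(X)=\inf_X d_S .
\]
The action is \emph{minimal} if $X$ is its only nonempty invariant closed
convex subset.

The letter $\om$ denotes an arbitrary nonprincipal ultrafilter on
$\mathbb N$. Whenever we form an ultralimit $X_\om=\lim_\om(X_i,x_i)$ of
actions, we assume that $d_S(x_i)$ is bounded, so that $\Ga$ acts on
$X_\om$. The ultralimit of a constant sequence $(X,x)$ is written $X^\om$.
It contains $X$ as a closed convex subset.

A space has \emph{telescopic dimension} at most $n$ if its asymptotic
cones have geometric dimension at most $n$. By the Jung inequality that
characterizes it \cite[Theorem 1.3]{CaLy}, this property passes to closed
convex subsets of $X$ and to ultralimits of pointed copies of $X$. It
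excludes flats of dimension $n+1$.

We use \cite[Proposition 1.8]{CaLy} in the following form. Suppose that $X$
has finite telescopic dimension and that $\Ga$ fixes no point of $\bd X$.
\begin{itemize}
\item[(CL1)] There is a minimal nonempty invariant closed convex subset of $X$.
\item[(CL2)] If a sublevel set of $d_S$ is unbounded, then $\Ga$ fixes a
point of $X$.
\end{itemize}

\subsection{Types}
Fix a Euclidean vector space $\Aa$, a finite reflection group $W$ of $\Aa$,
and a closed Weyl chamber $\Cc$. A \emph{type} on a CAT(0) space $X$ is a
map $\delta:X\times X\to\Cc$ such that
\begin{itemize}
\item[(T1)] $|\delta(x,y)|=d(x,y)$;
\item[(T2)] $|\delta(x,y)-\delta(x',y')|\le d(x,x')+d(y,y')$;
\item[(T3)] for each $\varpi\in\Cc$, the function
$\delta_\varpi=\langle\varpi,\delta\rangle$ is convex on $X\times X$.
\end{itemize}
Every CAT(0) space has the type $\delta=d$, with $\Cc=\RR_+$. This is the
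case relevant to Theorems A and B(3).

A \emph{$\Ga$-space} is a CAT(0) space with a type and an action of $\Ga$
preserving it. An \emph{isomorphism} is an equivariant bijection preserving
$\delta$. Invariant closed convex subsets and ultralimits of $\Ga$-spaces
are $\Ga$-spaces.

For $u,v\in\Cc$, write $u\preceq v$ if
$\langle\varpi,u\rangle\le\langle\varpi,v\rangle$ for all $\varpi\in\Cc$.
Taking $\varpi=u$ shows that this implies $|u|\le|v|$. Let $(z,z')$ be the
midpoint of $(x,x')$ and $(y,y')$. By (T3),
$\delta(z,z')\preceq\frac12(\delta(x,x')+\delta(y,y'))$. The parallelogram
law then gives
\begin{equation}\label{e:mid}
d(z,z')^2\le \tfrac12 d(x,x')^2+\tfrac12 d(y,y')^2
-\tfrac14|\delta(x,x')-\delta(y,y')|^2 .
\end{equation}

\subsection{Symmetric spaces and buildings}
We may fix a symmetric space $M=G/K$ of noncompact type with Weyl group
$(\Aa,W)$, where $G=\Isom(M)^0$ and $K$ is the stabilizer of a point $o$.
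A \emph{model space} is one of the following.
\begin{itemize}
\item A complete Euclidean building of type $(\Aa,W)$ in the sense of
\cite{KlLe}. Its \emph{scale} is $\kappa=0$.
\item The space $\kappa M$, with $0<\kappa\le1$. Its scale is $\kappa$.
\end{itemize}
If no $M$ is fixed, only buildings are considered.

The map $\delta$ is the usual Weyl chamber valued distance. It satisfies
(T1) and (T2), see \cite[\S2.2]{ParComp}. The \emph{marked flats}
$\iota:\Aa\to X$ of $\kappa M$ are the maps $a\mapsto g\,e^{a/\kappa}o$
with $g\in G$. Those of a building are the charts of its maximal atlas,
composed with arbitrary translations. Any two points lie in a marked flat,
with the first at the origin.

Actions on $\kappa M$ are required to factor through $G$, and actions on
buildings to preserve $\delta$. In both cases they permute the marked
flats. Model spaces have finite dimension, and an ultralimit of model
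spaces is a model space of scale $\lim_\om\kappa_i$
\cite[Theorems 5.1.1 and 5.2.1]{KlLe}.

Point (1) below is known; we include its short proof.

\begin{prop}\label{p:trop}
There are a finite set $\Omega$ generating the convex cone $\Cc$, a finite
set $\Sigma$ of linear forms on $\Aa\times\Aa$, and a constant $c$, such
that the following hold in every model space of scale $\kappa$.
\begin{enumerate}
\item The map $\delta$ satisfies \emph{(T3)}.
\item For $\varpi\in\Omega$ and marked flats $\iota,\iota'$, the function
$f(a,b)=\delta_\varpi(\iota a,\iota' b)$ differs by at most $c\kappa$ from
a maximum of finitely many affine functions with linear parts in $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Symmetric spaces.} By rescaling we may assume $\kappa=1$. Each
fundamental weight has a positive multiple $\varpi$ that is the highest
restricted weight of a real irreducible representation $\tau$ of $G$
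\cite{Tits}. These multiples form $\Omega$. Choose a $K$-invariant
Euclidean norm for which $\tau(e^a)$ is symmetric for all $a\in\Aa$. Then
$\delta_\varpi(go,g'o)=\log\|\tau(g^{-1}g')\|$, so
\[
f(a,b)=\log\|\tau(e^{-a})\,T\,\tau(e^{b})\|
\]
for some invertible operator $T$. By Hadamard's three lines theorem, $f$
is convex. Any two geodesics lie in two marked flats, which gives (1).

In an orthonormal basis of weight vectors, with weights $\mu_j$, the
entries of this operator are $T_{jk}e^{\mu_k(b)-\mu_j(a)}$. Its norm agrees
with its largest entry up to a factor $\dim\tau$. This gives (2).

\emph{Buildings.} We use the fact that any two germs of Weyl chambers lie
in a common apartment \cite{ParImm,BSS}. In an apartment,
$\delta_\varpi(a,b)=\max_{w\in W}\langle w\varpi,b-a\rangle$, a sublinear
function of $b-a$.

Given $x,y,z$, compactness gives a subdivision $y=p_0,\dots,p_k=z$ of
$[y,z]$ such that each $[p_j,p_{j+1}]$ lies in an apartment containing $x$.
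Summing over the pieces yields
$\delta_\varpi(x,z)\le\delta_\varpi(x,y)+\delta_\varpi(y,z)$. The midpoints
$m_j$ of $[x,p_j]$ satisfy
$\delta(m_j,m_{j+1})=\frac12\delta(p_j,p_{j+1})$. Hence
$\delta_\varpi(m_0,m_k)\le\frac12\delta_\varpi(y,z)$. Apply this to the two
triangles cut out by a diagonal of a quadrilateral, and use the triangle
inequality. This gives (1).

In particular $f$ is convex. Given $(a,b)$, choose an apartment containing
the germs of $\iota(a+\Cc)$ and $\iota'(b+\Cc)$. On the germ of
$(a,b)+\Cc\times\Cc$, the function $f$ is a maximum of affine functions
whose linear parts have the form
$(a',b')\mapsto\langle w\varpi,b'\rangle-\langle w'\varpi,a'\rangle$ with
$w,w'\in W$. So wherever $f$ is differentiable, its differential is one of
these finitely many forms. A finite convex function is the supremum of its
tangent affine functions at points of differentiability, and it has at
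most one tangent function with a given linear part. This gives (2), with
no error term.
\end{proof}

\section{Characters in CAT(0) geometry}

In this section $X$ is an arbitrary $\Ga$-space.

\subsection{Energy of a network}

\begin{defi}
A \emph{labelled graph} consists of a finite set $V$ and a finite family of
edges $e=(e^-,e^+,\ga_e)\in V\times V\times\Ga$. A \emph{network} $N$ is a
labelled graph with weights $m_e>0$. For a \emph{configuration} $x\in X^V$,
put
\[
\delta_e(x)=\delta(x_{e^-},\ga_e x_{e^+}),\qquad d_e=|\delta_e|,\qquad
E_N(x)=\sum_e m_e\,d_e(x)^2 .
\]
We write $E(X,N)$ for the infimum of the convex function $E_N$.
\end{defi}

Evaluating $E_N$ at the midpoint of $x$ and $y$, we get from \eqref{e:mid}
\[
\tfrac14\sum_e m_e|\delta_e(x)-\delta_e(y)|^2
\le\tfrac12E_N(x)+\tfrac12E_N(y)-E(X,N).
\]
Hence $\delta_e$ converges along every minimizing sequence, to a limit
$\chi_X(N,e)\in\Cc$ that does not depend on the sequence. Moreover
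$E(X,N)=\sum_e m_e|\chi_X(N,e)|^2$, and for all $x\in X^V$,
\begin{equation}\label{e:stab}
\sum_e m_e|\delta_e(x)-\chi_X(N,e)|^2\le2\big(E_N(x)-E(X,N)\big).
\end{equation}

\begin{defi}
The \emph{character} $\chi_X$ is the countable family of the vectors
$\chi_X(N,e)$, where $N$ runs over the networks with rational weights.
\end{defi}

For a single loop labelled $\ga$, the character is the translation length
of $\ga$, or its translation vector \cite{ParComp} in a model space. For
one vertex with loops of weight $1$ labelled by $S$, we have
$E(X,N)=\lambda(X)^2$.

\begin{lemm}\label{l:basic}
\begin{enumerate}
\item If $Y\subset X$ is an invariant closed convex subset, then
$\chi_Y=\chi_X$.
\item If $X_\om=\lim_\om(X_i,x_i)$, then $\lim_\om E(X_i,N)\le E(X_\om,N)$.
In case of equality, $\chi_{X_\om}(N,e)=\lim_\om\chi_{X_i}(N,e)$ for
every edge $e$.
\end{enumerate}
\end{lemm}

\begin{proof}
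The projection onto $Y$ is equivariant and $1$-Lipschitz. So a minimizing
sequence in $Y$ is also minimizing in $X$, which proves (1).

A configuration $y$ in $X_\om$ is a limit of configurations $y_i$ in $X_i$,
and $\delta_e(y)=\lim_\om\delta_e(y_i)$. This gives the inequality in (2).
In case of equality, take $y$ almost minimizing, and apply \eqref{e:stab}
to $y$ and to the $y_i$.
\end{proof}

The next lemma lets the character detect an arbitrary configuration. It is
a variant of the Arrow--Barankin--Blackwell theorem in convex analysis.

\begin{lemm}\label{l:weights}
Given a labelled graph, a configuration $y\in X^V$ and $\eps>0$, there are
rational weights such that $|\chi_X(N,e)|\le d_e(y)+\eps$ for every edge.
\end{lemm}

\begin{proof}
Let $r$ be the number of edges. Let $D\subset\RR_+^r$ be the closure of the
set of those $a$ for which some configuration $x$ satisfies
$d_e(x)^2\le a_e$ for all $e$. The set $D$ is convex, and it contains
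$b=(d_e(y)^2)_e$. For $L>0$, the function $\sum_e\exp(L(a_e-b_e))$ attains
its minimum on $D$ at a point $a^*$. This minimum is at most $r$, so
$a^*_e\le b_e+(\log r)/L$.

Put $m_e=\exp(L(a^*_e-b_e))$. By the first order condition, $a^*$ minimizes
$\sum_e m_ea_e$ on $D$. Choose configurations $x^k$ with
$\limsup_k d_e(x^k)^2\le a_e^*$ for all $e$. They form a minimizing
sequence for these weights. Therefore $|\chi_X(N,e)|^2\le a_e^*$, and it
suffices to take $L$ large.

Finally, a minimizing sequence for nearby weights is almost minimizing for
$(m_e)$. By \eqref{e:stab}, $\chi_X(N,e)$ depends continuously on the
weights, so they can be taken rational.
\end{proof}

\subsection{Reductions}\label{s:red}
Let $\xi\in\bd X$ be fixed by $\Ga$, and let $r_x$ be the ray from $x$ to
$\xi$. Fix $x_0\in X$. By convexity $d_S$ is nonincreasing along $r_{x_0}$,
so we can form
\[
X^\xi=\lim\nolimits_\om(X,r_{x_0}(i)).
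\]
The formula $\ell_x(t)=(r_x(i+t))_i$ defines a line in $X^\xi$. These lines
are parallel, and $\ga\ell_x=\ell_{\ga x}$.

The \emph{reduction} $R_\xi X$ is the closed convex hull of the lines
$\ell_x$. By \cite[II.2.14]{BrHa} it splits as $\RR\times Z$, and $\Ga$ acts
on the first factor by translations. The space $Z$ is the transverse space
of \cite{Leeb}.

\begin{prop}\label{p:red}
The $\Ga$-spaces $X$, $X^\xi$ and $R_\xi X$ have the same character.
\end{prop}

\begin{proof}
The map $x\mapsto\ell_x(0)$ is equivariant and $1$-Lipschitz. Hence
$E(X^\xi,N)\le E(X,N)$ for every $N$. Now apply Lemma \ref{l:basic}.
\end{proof}

\begin{rema}
Let $X=M$, with $\Ga$ acting by $\rho:\Ga\to G$. Choose $\eta$ opposite to
$\xi$, and take $x_0$ on a line from $\eta$ to $\xi$. The transvections
$a_i$ along this line identify $X^\xi$ with $M$. Under this identification
the action becomes $\lim a_i^{-1}\rho\,a_i$. This is the projection of
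$\rho$ to the Levi subgroup fixing $\xi$ and $\eta$, which is called a
reduction of $\rho$ in \cite{ParCR}. Such projections therefore preserve
the character.
\end{rema}

\section{Semisimple actions}

\subsection{Structure}

\begin{defi}
A $\Ga$-space is \emph{semisimple} if it has finite telescopic dimension,
is minimal, and is \emph{completely reducible}. The last condition means
that each fixed point at infinity is joined by a geodesic line to another
fixed point.
\end{defi}

In the next statement, the product decomposition concerns the metric and
the action, not the type.

\begin{prop}\label{p:struct}
A $\Ga$-space $Y$ of finite telescopic dimension is semisimple if and only
if $Y=\EE\times Y'$, where
\begin{itemize}
\item $\EE$ is a Euclidean space on which $\Ga$ acts by translations whose
vectors span $\EE$;
\item $Y'$ is minimal and has no fixed point at infinity.
\end{itemize}
In that case the sublevel sets of $d_S$ on $Y'$ are bounded.
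\end{prop}

\begin{proof}
The last assertion follows from (CL2), since a minimal space with a fixed
point is a point.

Suppose $Y$ is semisimple. Choose a splitting $Y=\EE\times Y'$, with $\Ga$
acting on $\EE$ by translations and $\dim\EE$ maximal. Both factors are
minimal. Suppose that $\xi\in\bd Y'$ is fixed. A fixed point $\eta$
opposite to it also lies in $\bd Y'$. The union of the lines of $Y'$ from
$\eta$ to $\xi$ is invariant, closed and convex, so it is all of $Y'$. Then
$Y'$ splits off a line on which $\Ga$ acts by translations. This
contradicts the maximality of $\dim\EE$.

Conversely, let $Y=\EE\times Y'$ be as in the statement. Its fixed points at
infinity are the points of $\bd\EE$, so it is completely reducible. To
prove minimality, let $C\subset Y$ be nonempty, invariant, closed and
convex. Fix $y_0\in Y'$, and consider the bounded convex set
\begin{equation}\label{e:B}
B=\{y\in Y' : d_S(y)\le d_S(y_0)\}.
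\end{equation}
Since $d_S$ is constant on the factor $\EE$, the set $\EE\times B$ is a
sublevel set of $d_S$. So the projection onto $C$ maps it into
$C_0=C\cap(\EE\times B)$.

We claim that $C_0$ projects onto $\EE$. Otherwise there are a unit vector
$v\in\EE$ and a constant $A$ such that $\langle v,u\rangle\le A$ for all
$(u,y)\in C_0$. The translation vectors span $\EE$, so $C$ contains a point
$q=(u,y)$ with $\langle v,u\rangle\ge A+1$. As $t\to\infty$,
\[
d((tv,y_0),q)\le t-A-1+o(1),\qquad d((tv,y_0),C_0)\ge t-A .
\]
This is impossible, because the point of $C$ nearest to $(tv,y_0)$ lies in
$C_0$. The claim follows.

Thus for each $v\in\EE$, the set $C$ contains points $(kv,y_k)$ with
$y_k\in B$. The segments from any $p\in C$ to these points converge to the
ray $p+\RR_+v$. Hence $C=\EE\times C'$, and $C'=Y'$ by minimality.
\end{proof}

The following is the analogue of Schur's lemma.

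\begin{prop}\label{p:schur}
Let $Y=\EE\times Y'$ be semisimple.
\begin{enumerate}
\item Every equivariant $1$-Lipschitz map $Y\to Y$ is a translation along
$\EE$.
\item Every equivariant $1$-Lipschitz map $Y\to Y^\om$ preserves $\delta$.
In particular, translations along $\EE$ preserve $\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be a map as in (1), and take $B$ as in \eqref{e:B}. Let $h(y)$ be
the $Y'$-component of $f(0,y)$. The map $h$ is $1$-Lipschitz and sends $B$
to $B$. It has a fixed point $y_1$, namely the unique minimum of the
function $y\mapsto\limsup_k d(y,h^ky_0)^2$ on $B$. So $f(0,y_1)=(v,y_1)$
for some $v\in\EE$. Compose $f$ with the translation by $-v$. The fixed set
of the resulting map is nonempty, invariant, closed and convex, so it is
all of $Y$.

Now let $f$ be a map as in (2). By (1), its composition with the projection
$Y^\om\to Y$ is an isometry. So $f$ preserves distances. The same argument
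applies to the map sending $y$ to the midpoint of $y$ and $f(y)$, which is
also equivariant and $1$-Lipschitz. In \eqref{e:mid}, applied to $(p,q)$
and $(fp,fq)$, the three distances are then equal. Hence
$\delta(fp,fq)=\delta(p,q)$.
\end{proof}

\subsection{Semisimplification}

\begin{theo}\label{t:JH}
\begin{enumerate}
\item Let $X$ be a $\Ga$-space of telescopic dimension at most $n$. After
at most $n$ reductions and restriction to an invariant closed convex
subset, one obtains a semisimple $\Ga$-space with the same character as $X$.
\item Two semisimple $\Ga$-spaces with the same character are isomorphic.
\end{enumerate}
\end{theo}

Since both operations preserve the character, any semisimple space reached
by any sequence of them is isomorphic to the one in (1). This is the
\emph{core} $X^{ss}$. Taking $\delta=d$ gives Theorem A.

\begin{proof}
\emph{Existence.} Suppose we have reached a space $\RR^k\times X'$, with
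$\Ga$ acting on $\RR^k$ by translations. Initially $k=0$. If $\Ga$ fixes a
point $\xi\in\bd X'$, the reduction at $\xi$ is $\RR^k\times R_\xi X'$, and
$k$ increases by one. The telescopic dimension stays at most $n$. So after
at most $n$ steps, $\Ga$ fixes no point of $\bd X'$.

By (CL1), $X'$ then contains a minimal subset $Y'$. Let $\EE\subset\RR^k$ be
the span of the translation vectors. The space $\EE\times Y'$ is semisimple
by Proposition \ref{p:struct}. It has the character of $X$ by Lemma
\ref{l:basic} and Proposition \ref{p:red}.

\emph{Uniqueness.} Let $Y$ and $Z$ be semisimple, with the same character
$\chi$. The space $Y$ is the closed convex hull of an orbit, so it has a
countable invariant dense subset $\{p_0,p_1,\dots\}$. Exhaust $\Ga$ by an
increasing sequence of finite sets $F_i\supset S\cup\{1\}$. Consider the
labelled graph with vertices $0,\dots,i$ and all the edges $(j,k,\ga)$ with
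$\ga\in F_i$. By Lemma \ref{l:weights}, it carries rational weights, giving
a network $N_i$, such that
\[
|\chi(N_i,e)|\le d(p_j,\ga p_k)+1/i\qquad\text{for } e=(j,k,\ga).
\]
Choose configurations $y^i$ in $Y$ and $z^i$ in $Z$ for which every
$\delta_e$ is within $1/i$ of $\chi(N_i,e)$.

The numbers $d_S(y^i_0)$ and $d_S(z^i_0)$ are bounded. By Propositions
\ref{p:struct} and \ref{p:schur}, we can translate the configurations along
the Euclidean factors, without changing any $\delta_e$, so that $(y^i_0)_i$
and $(z^i_0)_i$ are bounded. Then
\[
f(p_j)=(y^i_j)_i\in Y^\om,\qquad g(p_j)=(z^i_j)_i\in Z^\om
\]
are defined. They satisfy $d(fp_j,\ga fp_k)\le d(p_j,\ga p_k)$ for all
$j,k,\ga$, and likewise for $g$. So $f$ and $g$ extend to equivariant
$1$-Lipschitz maps on $Y$. By construction and by Proposition
\ref{p:schur}(2),
\[
\delta(gp,gq)=\delta(fp,fq)=\delta(p,q)\qquad\text{for all }p,q\in Y.
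\]

Composing $g$ with the projection $Z^\om\to Z$ gives an equivariant
$1$-Lipschitz map $\varphi:Y\to Z$. By symmetry there is also such a map
$\psi:Z\to Y$. By Proposition \ref{p:schur}(1), $\psi\varphi$ is an
isometry, so $\varphi$ preserves distances. Its image is invariant, closed
and convex, hence equal to $Z$. Finally, Proposition \ref{p:schur}(2) shows
that $g\varphi^{-1}:Z\to Z^\om$ preserves $\delta$. Since $g$ preserves
$\delta$, so does $\varphi$.
\end{proof}

\begin{rema}
If $X$ is a model space, the proof exhibits $X^{ss}$ as a convex subset of
a model space obtained from $X$ by finitely many ultralimits. For a
completely reducible representation over a local field, no ultralimit is
needed. Such a representation is non-parabolic on $X$ or on a parallel set
\cite[\S3.2]{ParCR}, so its core is a convex subset of $X$.
\end{rema}

\section{Separation and quotient space}

\subsection{Continuity of the character}\label{s:cont}

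By Lemma \ref{l:basic}(2), we must show that the minimal energy cannot jump
up in a limit. This could only happen if almost minimizing configurations
escaped to infinity. The next proposition brings them back.

\begin{prop}\label{p:reach}
For each labelled graph there is a constant $C$ with the following
property. Let $\Ga$ act on a model space $X$ of scale $\kappa$. Let $x\in X$
and $y\in X^V$ satisfy $d(x,\ga_ex)\le D$ and $d_e(y)\le D$ for all $e$.
Then there is $z\in X^V$ such that, for all $v\in V$, all edges $e$ and all
$\varpi\in\Omega$,
\[
d(x,z_v)\le CD,\qquad
\langle\varpi,\delta_e(z)\rangle\le\langle\varpi,\delta_e(y)\rangle+2c\kappa .
\]
\end{prop}

\begin{proof}
We use Hoffman's bound \cite{Hof}. For a finite set of linear forms on a
Euclidean space, there is a constant $H$ with the following property: every
solvable finite system $\sigma_j(a)\le b_j$, with the $\sigma_j$ in this
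set, has a solution of norm at most $H\max_j\max(0,-b_j)$.

For each $v$, choose a marked flat $\iota_v$ through $y_v$ with
$\iota_v(0)=x$. Proposition \ref{p:trop}(2), applied to $\iota_{e^-}$ and
$\ga_e\iota_{e^+}$, gives functions $h_{e,\varpi}$ on $\Aa\times\Aa$.
Consider the following system in the unknown $a\in\Aa^V$:
\[
h_{e,\varpi}(a_{e^-},a_{e^+})\le\langle\varpi,\delta_e(y)\rangle+c\kappa
\qquad\text{for all } e\text{ and all }\varpi\in\Omega .
\]
It is a finite system of affine inequalities. Their linear parts belong to
a finite set that depends only on the graph and on $\Sigma$. The
coordinates of $y$ are a solution. At $a=0$, each inequality fails by at
most $2|\varpi|D$. So there is a solution $a$ with $|a|\le CD$, and we take
$z_v=\iota_v(a_v)$.
\end{proof}

We also need a normalization. Let a locally compact group $H$ act properly
and cocompactly on a proper space $X$. For $\rho\in\Hom(\Ga,H)$, write
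$E(\rho,N)$ for the minimal energy. In studying the continuity of this
function, we may assume that $N$ is connected. Replacing each variable
$x_v$ by a suitable translate $\ga_vx_v$, we may assume that the edges of a
spanning tree are labelled $1$. If there is no other edge, then
$E(\rho,N)=0$. Otherwise the energy depends only on the images of the
remaining labels, so we may assume that these labels freely generate $\Ga$.
After this normalization:

\begin{itemize}
\item[$(*)$] If $y_i$ has bounded energy for $\rho_i$, there are $h_i\in H$
such that both $h_iy_i$ and $h_i\rho_ih_i^{-1}$ stay in compact sets.
\end{itemize}

\begin{theo}\label{t:cont}
Let $\Ga$ act on model spaces $X_i$, and let $X_\om=\lim_\om(X_i,x_i)$.
Then $\chi_{X_\om}=\lim_\om\chi_{X_i}$.
\end{theo}

\begin{proof}
Fix $N$. It suffices to prove that $E(X_\om,N)\le\lim_\om E(X_i,N)$.

\emph{The case $\lim_\om\kappa_i=0$.} Choose configurations $y_i$ with
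$E_N(y_i)\le E(X_i,N)+1/i$. Their energies are bounded, because those of
the constant configurations at $x_i$ are. Proposition \ref{p:reach} gives
configurations $z_i$ at bounded distance from $x_i$. Their limit $z$
satisfies $\delta_e(z)\preceq\lim_\om\delta_e(y_i)$ for all $e$. Hence
$E_N(z)\le\lim_\om E(X_i,N)$.

\emph{The case $\lim_\om\kappa_i>0$.} After rescaling and conjugating, the
claim is that $E(\rho,N)$ is continuous on $\Hom(\Ga,G)$. Normalize $N$ as
above. Let $\rho_i\to\rho$, with $E(\rho_i,N)\to t$. Apply $(*)$ to almost
minimizing configurations. Along a subsequence, conjugates of the $\rho_i$
converge to some $\rho'$ with $E(\rho',N)\le t$.

In this situation, the separation theorem of \cite[\S4.1]{ParCR} states
that $\rho$ and $\rho'$ have conjugate projections to Levi subgroups, the
trivial projection being allowed. By the remark in \S\ref{s:red}, we get
$E(\rho,N)=E(\rho',N)\le t$.
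\end{proof}

\begin{rema}
For a single loop, this recovers the continuity of the translation vector
under passage to asymptotic cones, proved in \cite{ParComp}.
\end{rema}

\subsection{The largest Hausdorff quotient}

Let $\Sc$ be the set of isomorphism classes of cores of actions on model
spaces. By Theorem \ref{t:JH}, the character embeds $\Sc$ in a countable
product of copies of $\Cc$. We give $\Sc$ the induced topology. It is
metrizable, and $\lambda$ is continuous on it.

We now define the space of pointed actions, which plays the role of
$\Hom(\Ga,G)$. Let $T$ be the countable $\Ga$-set of formal iterated
midpoints of elements of $\Ga$. A point $x$ of a $\Ga$-space defines an
equivariant map $t\mapsto t(x)$ on $T$. Its image is dense in the closed
convex hull of $\Ga x$. So the function
\[
\delta^x(t,t')=\delta(t(x),t'(x))
\]
determines this hull as a pointed $\Ga$-space.

Let $\Rc\subset\Cc^{T\times T}$ be the set of all $\delta^x$, for $x$ in a
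model space with an action of $\Ga$, endowed with the product topology.
Changes of base point generate an equivalence relation $\sim$ on $\Rc$: we
set $\delta^x\sim\delta^y$ whenever $x$ and $y$ lie in the same space. By
Lemma \ref{l:basic}(1), the formula $\pi(\delta^x)=X^{ss}$ defines a
surjective $\sim$-invariant map $\pi:\Rc\to\Sc$.

\begin{theo}\label{t:quot}
\begin{enumerate}
\item The map $\pi$ is continuous, and $\lambda$ is proper on $\Sc$. In
particular $\Sc$ is locally compact.
\item Every continuous $\sim$-invariant map from $\Rc$ to a Hausdorff space
factors continuously through $\pi$.
\item A sequence $Y_i$ converges to $Y$ in $\Sc$ if and only if it converges
in the equivariant Gromov--Hausdorff sense. This means that for all finite
sets $P\subset Y$ and $F\subset\Ga$ and all $\eps>0$, for all large $i$
there is a map $f:P\to Y_i$ with
\[
|\delta(fp,\ga fq)-\delta(p,\ga q)|<\eps\qquad(p,q\in P,\ \ga\in F).
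\]
\end{enumerate}
\end{theo}

\begin{proof}
(1) Midpoints commute with ultralimits. So the base point $x_\om$ of
$\lim_\om(X_i,x_i)$ satisfies $\delta^{x_\om}=\lim_\om\delta^{x_i}$. It
follows that $\Rc_r=\{\delta^x:d_S(x)\le r\}$ is compact.

If $\delta^{x_i}\to\delta^x$, then $\delta^{x_\om}=\delta^x$, and Theorem
\ref{t:cont} gives $\chi_X=\chi_{X_\om}=\lim_\om\chi_{X_i}$. This holds for
every $\om$, so $\pi$ is continuous. The set $\{\lambda\le r\}$ is closed
and contained in the compact set $\pi(\Rc_{r+1})$. So $\lambda$ is proper.

(2) The interiors of the sets $\pi(\Rc_r)$ cover $\Sc$, and $\Rc_r$ is
compact. Hence $\pi$ is a quotient map. It remains to show that a map
$\Phi$ as in (2) is constant on the fibres of $\pi$.

Write $\Phi(X)$ for the common value of the $\Phi(\delta^x)$, $x\in X$. If
$X'$ is an ultralimit of pointed copies of $X$, then $\Phi(X')=\Phi(X)$,
because $\Phi$ is continuous and its target is Hausdorff. Finitely many
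such steps lead to a model space containing $X^{ss}$. So
$\Phi(X)=\Phi(\delta^y)$ for any $y\in X^{ss}$. This value depends only on
the isomorphism class of $X^{ss}$.

(3) Realize each $Y_i$ as an invariant convex subset of a model space $X_i$.

Suppose that $Y_i\to Y$ in the Gromov--Hausdorff sense. Since $Y$ is
separable, a diagonal argument gives base points $x_i\in Y_i$ such that $Y$
embeds in $X_\om$, equivariantly and preserving $\delta$. Then
$\chi_Y=\chi_{X_\om}=\lim_\om\chi_{Y_i}$ for every $\om$.

Conversely, suppose that $\chi_{Y_i}\to\chi_Y$. Choose $x_i\in Y_i$ with
$d_S(x_i)$ bounded. The limit $Y_\om$ is an invariant closed convex subset
of $X_\om$, so its character is $\chi_Y$. By Theorem \ref{t:JH}, $Y$ embeds
in a space obtained from $Y_\om$ by finitely many ultralimits. Any data
$(P,F,\eps)$ can therefore be realized in $Y_\om$, hence in $Y_i$ for
$\om$-almost all $i$. As $\om$ is arbitrary, they can be realized in $Y_i$
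for all large $i$.
\end{proof}

\subsection{Cocompact spaces}

We now prove Theorem B(3), so the type is $\delta=d$. The main step is the
totally disconnected case. It applies in particular to cocompact
automorphism groups of locally finite CAT(0) complexes.

\begin{prop}\label{p:td}
Let a locally compact group $H$ act properly and cocompactly on a proper
CAT(0) space $X$. Suppose that the pointwise stabilizer of every ball is
open. Then the character is continuous on $\Hom(\Ga,H)$.
\end{prop}

\begin{proof}
Normalize $N$ as in \S\ref{s:cont}, and write $E^\rho$ for the energy
function of $\rho$ on $X^V$. By hypothesis, if $\rho_i\to\rho$, then on any
given bounded set $E^{\rho_i}=E^\rho$ for all large $i$. Call a number
\emph{critical} if it is the attained minimum of some $E^\rho$.

\emph{There are finitely many critical values below any bound.} Let
$E^{\rho_i}$ attain its minimum $t_i$ at $y_i$, with $(t_i)$ bounded. By
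$(*)$, we may assume that $(y_i)$ is bounded and that $\rho_i\to\rho$. For
large $i$, the point $y_i$ is a local minimum of the convex function
$E^\rho$, with value $t_i$. So $t_i=E(\rho,N)$ for large $i$.

\emph{A discontinuity produces an interval of critical values.} Suppose
that $\rho_i\to\rho$ and $E(\rho_i,N)\to t_0<E(\rho,N)$. Let
$t_0<t<E(\rho,N)$. Fix $y\in X^V$ and put $t_1=E^\rho(y)>t$. For large $i$
we have $E^{\rho_i}(y)=t_1$, and the closed convex set
$\{E^{\rho_i}\le t\}$ is nonempty. Let $z_i$ be its point nearest to $y$.
Then $E^{\rho_i}(z_i)=t$, and $r_i=d(y,z_i)$ tends to infinity.

Fix $\eta>0$. Suppose that $d(w,z_i)\le1$ and $E^{\rho_i}(w)\le t-\eta$. Put
$\theta=(t_1-t)/(t_1-t+\eta)<1$. By convexity, the point at fraction
$\theta$ of the segment $[y,w]$ has energy at most $t$. Hence
$r_i\le\theta(r_i+1)$, which fails for large $i$.

So the infimum of $E^{\rho_i}$ on the unit ball around $z_i$ tends to $t$.
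By $(*)$, after conjugating and extracting, $(\rho_i,z_i)$ converges to a
pair $(\rho',z)$. The point $z$ is a local minimum of $E^{\rho'}$, hence a
global one, with value $t$. Thus every $t$ in the interval is critical,
contradicting the first step.

Therefore $E(\rho,N)$ is continuous, and Lemma \ref{l:basic}(2) concludes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem B(3)]
If $X$ has a factor $\RR^2$, take $\Ga=\ZZ$ and rotations of this factor
converging to a nontrivial translation. The translation length is then
discontinuous.

For the converse we use \cite[Theorems 1.1, 1.2 and Proposition 1.5]{CaMo}.
There is an $\Isom(X)$-equivariant splitting $X=M\times\RR^k\times Y$. Here
$M$ is a symmetric space of noncompact type, and pointwise stabilizers of
balls are open in $\Isom(Y)$. Minimal energies add over the factors, so we
can treat them separately.

The factor $Y$ is covered by Proposition \ref{p:td}. By assumption $k\le1$,
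and $\RR$ is a building of rank one, so Theorem \ref{t:cont} applies to it.

There remains $M$. Let $\rho_i\to\rho$ in $\Hom(\Ga,\Isom(M))$. For large
$i$, these representations induce the same map to the finite group
$\Isom(M)/G$. Let $\Ga_0$ be its kernel.

Configurations for $N$ are the $\Ga$-equivariant maps $\Ga\times V\to M$.
The $\Ga_0$-equivariant maps are the configurations of a network $N_0$ for
$\Ga_0$, which covers $N$. The finite group $\Ga/\Ga_0$ acts isometrically
on the latter configurations and preserves their energy. It has a fixed
point in every nonempty sublevel set, and its fixed points are the
$\Ga$-equivariant maps. Hence
\[
E(\rho|_{\Ga_0},N_0)=[\Ga:\Ga_0]\,E(\rho,N),
\]
and likewise for $\rho_i$. Theorem \ref{t:cont}, applied to $\Ga_0$, gives
the continuity.
\end{proof}

\section{Compactification}

\subsection{The boundary as a space of actions}

Let $G$ be as in Theorem C, and let $X_G$ be its symmetric space or
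building. By Theorem \ref{t:cont}, the character is continuous on
$\Hom(\Ga,G)$. It is invariant under conjugation, so it descends to the
largest Hausdorff quotient $\Xcr$. This space is locally compact, and
$\lambda$ is proper on it \cite[\S4.2]{ParCR}.

\begin{proof}[Proof of Theorem C(1)]
Let $j(\rho)$ be the core of $X_G$ with the action $\rho$ and with the
metric divided by $\max(1,\lambda(\rho))$. This defines a continuous map
from $\Xcr$ to the compact set $\{\lambda\le1\}\subset\Sc$. Let $\Xcr^+$ be
the one-point compactification. Define $\overline{\Xcr}$ to be the closure
of the graph of $j$ in $\Xcr^+\times\{\lambda\le1\}$. It is compact and
metrizable, and contains $\Xcr$ as a dense open subset.

A boundary point is a limit $Y=\lim j(\rho_i)$ with
$\lambda(\rho_i)\to\infty$, so $\lambda(Y)=1$. In the rescaled spaces,
choose base points with $d_S\le2$. Their ultralimit is a building. By
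Theorems \ref{t:JH} and \ref{t:cont}, its core is $Y$, whatever the base
points and the ultrafilter. The condition $\lambda=1$ selects one
representative in each homothety class.

An automorphism $\alpha$ of $\Ga$ permutes the networks, so it acts on $\Sc$
by a homeomorphism. Inner automorphisms act trivially. The function
$Y\mapsto\lambda(\alpha^*Y)$ is continuous and positive on $\{\lambda=1\}$.
Renormalizing by this function extends the action of
$\operatorname{Out}(\Ga)$ to $\overline{\Xcr}$.

Finally, the restriction of $\chi_Y$ to loops is the limit of the marked
translation vector spectra of the $\rho_i$, divided by $\lambda(\rho_i)$.
This limit is nonzero, and its projective class is the limit of $\rho_i$ in
Parreau's compactification \cite{ParComp}. So the identity of $\Xcr$
extends to a continuous map onto that compactification.
\end{proof}

\subsection{A counterexample}

Let $\Ga=\langle a\rangle*\langle b\rangle=\ZZ/3*\ZZ/3$ and $G=\SL_3(\RR)$.
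The chamber $\Cc$ consists of the decreasing triples with sum zero, with
the standard norm. Nonabelian free groups and closed orientable surface
groups of genus at least $2$ surject onto $\Ga$. So Theorem C(2) follows
from the next proposition.

\begin{prop}
There are cores $Y_s$, for $0<s\le\frac12$, of actions of $\Ga$ on
buildings of type $A_2$, with the following properties. Their homothety
classes lie in the boundary of $\overline{\Xcr}$. They all have the same
marked translation vector spectrum. No two of them are equivariantly
homothetic, even as metric spaces.
\end{prop}

\begin{proof}
Let $k\in\operatorname{SO}(3)$ be a rotation of angle $2\pi/3$ about the
line $L=\RR(1,2,2)$. The entries $k_{13}$ and $k_{31}$ are
$\frac13(1\pm\sqrt3)$, so the $(1,3)$ and $(3,1)$ entries of $k^{\pm1}$ are
nonzero. Put
\[
v=\tfrac13\operatorname{diag}(1+s,\ 1-2s,\ s-2),\qquad
\rho_t(a)=k,\qquad \rho_t(b)=e^{tv}ke^{-tv}.
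\]
Then $v_1>v_2>v_3$, $v_1-v_3=1$ and $|v|^2=\frac23(1-s+s^2)$. Let $Y_s$ be
the core of $\lim_\om(\frac1iM,o)$, where $\Ga$ acts on the $i$-th term by
$\rho_i$. By Theorem \ref{t:cont}, its character is
$\lim_\om\frac1i\chi_{\rho_i}$.

\emph{Translation vectors.} Elements of finite order have translation
vector $0$. Every other element is conjugate to a word
$\ga=a^{\eps_1}b^{\eta_1}\cdots a^{\eps_n}b^{\eta_n}$ with exponents
$\pm1$. Denote by $P_1$ and $P_3$ the orthogonal projections onto the first
and third coordinate axes. As $t\to\infty$,
\[
e^{-nt}\rho_t(\ga)\longrightarrow\prod_{j=1}^n k^{\eps_j}P_1k^{\eta_j}P_3 .
\]
The trace of this limit is $\prod_j(k^{\eta_j})_{13}(k^{\eps_j})_{31}$,
which is nonzero. So the logarithm of the spectral radius of $\rho_t(\ga)$
is $nt+O(1)$. The same holds for $\ga^{-1}$. The translation vector of an
element of $G$ consists of the logarithms of the moduli of its eigenvalues.
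Hence the translation vector of $\ga$ on $Y_s$ is $(n,0,-n)$, independently
of $s$. In particular $\rho_i\to\infty$ in $\Xcr$, and $Y_s$ represents a
boundary point.

\emph{A second invariant.} For a $\Ga$-space $X$, let $\Delta(X)$ be the
distance between $\Fix(a)$ and $\Fix(b)$. Let $N_m$ be the network with two
vertices joined by an edge of label $1$ and weight $1$, with a loop labelled
$a$ at the first vertex and a loop labelled $b$ at the second. Both loops
have weight $m$. Any point $x$ is within $d(x,ax)$ of the circumcentre of
its $\langle a\rangle$-orbit, and likewise for $b$. Hence
\[
E(X,N_m)^{1/2}\le\Delta(X)\le\big(1+2/\sqrt m\big)\,E(X,N_m)^{1/2}.
\]
So $\Delta$ is a continuous function of the character. In particular,
$\Delta(Y_s)=\lim_\om\frac1i\Delta(M,\rho_i)$.

The fixed set of $k$ in $M$ consists of the points $go$, where $g\in G$
acts by positive scalars on $L$ and on $L^\perp$. The fixed set of
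$\rho_t(b)$ is its image under $e^{tv}$. Thus $\Delta(M,\rho_t)$ is the
infimum of $|\mu|$, where $\mu=\delta(o,g^{-1}e^{tv}g'o)$ and $g,g'$ are of
this form. Taking $g=g'=1$ gives $\Delta(M,\rho_t)\le t|v|$.

For the opposite bound, decompose matrices into four blocks according to
$L\oplus L^\perp$. All four blocks of $P_1$ are nonzero. So each block of
$e^{tv}$ has norm at least $c_0e^{tv_1}$ for large $t$, with $c_0>0$. Since
$g^{-1}$ and $g'$ have determinant $1$, each has an eigenvalue at least
$1$. Hence some block of $g^{-1}e^{tv}g'$ has norm at least $c_0e^{tv_1}$.
This gives $\mu_1\ge tv_1-O(1)$, uniformly in $g$ and $g'$. The same
argument for the inverse matrix, using $P_3$, gives
$-\mu_3\ge-tv_3-O(1)$. Therefore
\[
\langle v,\mu\rangle=s\mu_1-(1-s)\mu_3\ge t|v|^2-O(1),
\]
and $|\mu|\ge t|v|-O(1)$.

We conclude that $\Delta(Y_s)^2=\frac23(1-s+s^2)$, which is injective on
$(0,\frac12]$. An equivariant homothety between two of the $Y_s$ has ratio
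$1$, because their translation lengths agree and are not all zero. It
therefore preserves $\Delta$, and the two parameters are equal.
\end{proof}

\begin{rema}
Since $\Ga$ is generated by elements of finite order, the factor $\EE$ of
$Y_s$ is trivial. So these actions are minimal and have no fixed point at
infinity. For trees, the length spectrum would determine such an action
\cite{CuMo}.
\end{rema}

\end{document}
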